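\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Linear Programming Bounds and Exact Crystallization for Lennard-Jones and Other Potentials with a Riesz Core}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from the sharp Gaussian linear programming bounds in dimensions $d=2,8,24$, we prove crystallization for potentials that are not completely monotone. If a smooth radial potential behaves like $r^{-s}$, $s>d$, at the origin and has an integrable power-law tail of either sign, then the triangular, $E_8$ or Leech lattice is its exact ground state at all sufficiently high densities. This covers the planar Lennard-Jones potential $r^{-12}-r^{-6}$. For $r^{-s}-r^{-q}$ with $q$ close to $d$, we find the ground state energy at every density and show that large free clusters crystallize.
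\end{abstract}

\section{Introduction}

The pair potentials used to model matter usually combine a steep repulsive core with an attractive tail. The Poppy-seed bagel theorem and its weighted form \cite{HS,BHS} show that, to leading order at high density, the minimal energy sees only the core. Linear programming now gives this leading term in dimensions $2$, $8$ and $24$. However, the known sharp bounds concern completely monotone potentials, and so allow no attraction. Our aim is to remove this restriction and to find the ground state exactly. We do so in two settings: at high density for general potentials, and at all densities for Lennard-Jones potentials with a slowly decaying tail.

We first fix some notation. For $V:(0,\infty)\to\R$ and a set $\omega\subset\R^d$ of $N$ points, put
\[
E_V(\omega):=\sum_{x\ne y\in\omega}V(|x-y|),\qquad \mathcal{E}_V(N):=\inf_{\#\omega=N}E_V(\omega).
\]
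For a locally finite $\cC\subset\R^d$, let $\cC_R:=\cC\cap B(0,R)$ and $N_R:=\#\cC_R$. We say that $\cC$ has \emph{density} $\rho$ if $N_R/\mathrm{vol}\,B(0,R)\to\rho$. Its \emph{lower energy} is
\[
e_V(\cC):=\liminf_{R\to\infty}E_V(\cC_R)/N_R .
\]
A \emph{ground state} at density $\rho$ minimizes $e_V$ among all configurations of that density.

Throughout, $d\in\{2,8,24\}$, and $\Lambda$ is the triangular, $E_8$ or Leech lattice, scaled to covolume one. Its minimal distance is $a=(4/3)^{1/4}$, $\sqrt2$ or $2$, and its Epstein zeta function is $\zeta(s):=\sum_{0\ne\lambda\in\Lambda}|\lambda|^{-s}$.

Hardin, Michaels and Saff \cite{HMS} used Levenshtein quadrature to bound the Poppy-seed constant $C_{s,d}$ from below in every dimension. In the three dimensions above their bound is close to the value $\zeta(s)$ conjectured in \cite{CK}. That value is now known to be correct, by the following theorem and the description of $C_{s,d}$ in \cite{HLSS}.

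\begin{theorem}[\cite{CKMRV} for $d=8,24$; \cite{O1,O2} for $d=2$]\label{thm.uo}
If $V$ is a completely monotone function of $r^2$, then $\rho^{-1/d}\Lambda$ is a ground state at density $\rho$ for every $\rho>0$.
\end{theorem}

For potentials with attraction, the standard test case is the following; see the survey \cite{BL}.

\begin{conjecture}\label{conj}
Let $d=2$ and $V(r)=r^{-12}-r^{-6}$, and let $\rho_*$ minimize $e_V(\rho^{-1/2}\Lambda)$. Then $\rho^{-1/2}\Lambda$ is a ground state for every $\rho\ge\rho_*$, and $\mathcal{E}_V(N)/N\to e_V(\rho_*^{-1/2}\Lambda)$.
\end{conjecture}

The analogue on the line is due to Gardner and Radin \cite{GR}. In the plane, Heitmann and Radin \cite{HR} treated sticky disks. Theil \cite{Th} treated potentials with a narrow well and a weak, rapidly decaying tail, a class not known to contain $r^{-12}-r^{-6}$. For that potential, B\'etermin and Zhang \cite{BZ} proved that the triangular lattice is optimal at high density \emph{among lattices}; see also \cite{Be}. Local optimality and uniqueness for completely monotone potentials are studied in \cite{Le,FP}, and rigidity for the planar Coulomb energy in \cite{MS}. We know of no earlier result identifying a ground state of the planar $12$--$6$ potential among all configurations, at any density.

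\begin{definition}
Let $s>d$. A function $V\in C^\infty(0,\infty)$ has a \emph{Riesz core} of exponent $s$ if there is $q>d$ such that, for every $j\ge0$,
\[
(V-r^{-s})^{(j)}=o(r^{-s-j})\ \ (r\to0),\qquad V^{(j)}=O(r^{-q-j})\ \ (r\to\infty).
\]
\end{definition}

No sign or monotonicity is assumed. Examples are the Lennard-Jones potentials $r^{-s}-r^{-q}$ with $s>q>d$, and the weighted kernels $w(r)r^{-s}$ with $w\in C_c^\infty[0,\infty)$ and $w(0)=1$. Our main result is the following.

\begin{theorem}\label{thm.high}
If $V$ has a Riesz core, there is $\rho_0$ such that $\rho^{-1/d}\Lambda$ is a ground state at density $\rho$ for every $\rho\ge\rho_0$. Up to isometry it is the only periodic ground state at that density.
\end{theorem}

To treat free clusters we need a measure of their distance from a crystal. Fix $r_0>10a$ that is not the length of a vector of $\Lambda$.

\begin{definition}
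For $x\in\omega$, consider isometric copies $\Lambda_x$ of $\Lambda$ containing $x$, and bijections from $\Lambda_x\cap B(x,r_0)$ to $\omega\cap B(x,r_0)$. Let $\eps(x)$ be the least possible value of the largest distance by which such a bijection moves a point. If there is no bijection, or this value exceeds $1$, put $\eps(x):=1$. When $\eps(x)<1$, we let $\Lambda_x$ denote an optimal copy. The \emph{defect} of a finite set $\omega$ is
\[
D(\omega):=\sum_{x\in\omega}\eps(x)^2 .
\]
\end{definition}

\begin{theorem}\label{thm.LJ}
For every $s>d$ there is $q_0\in(d,s)$ with the following property. Let $d<q<q_0$ and $V=r^{-s}-r^{-q}$, and put
\[
\rho_*:=\left[\frac{q\zeta(q)}{s\zeta(s)}\right]^{d/(s-q)},\qquad e_*:=\rho_*^{s/d}\zeta(s)-\rho_*^{q/d}\zeta(q).
\]

{\rm(i)} The conclusions of Theorem \ref{thm.high} hold for all $\rho\ge\rho_*$. For $0<\rho<\rho_*$, the ground state energy is $e_*$.

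{\rm(ii)} There are $c,C>0$ such that, for all $N$ and all $N$-point sets $\omega$,
\[
E_V(\omega)\ge Ne_*+c\,D(\rho_*^{1/d}\omega),\qquad \mathcal{E}_V(N)\le Ne_*+CN^{2-q/d}.
\]
\end{theorem}

Thus $\mathcal{E}_V(N)/N\to e_*$. Moreover, in a cluster of energy $Ne_*+o(N)$, all but $o(N)$ of the points are surrounded by a patch that is within $o(1)$ of the lattice.

Theorem \ref{thm.high} is a consequence of the fact that $\Lambda$ remains optimal in a whole neighborhood of the Riesz potential. For an integer $J=J(d)$ fixed in Section 3, let
\[
\|g\|_q:=\max_{0\le j\le J}\ \sup_{r>0}\ \frac{r^j|g^{(j)}(r)|}{r^{-s}+r^{-q}} .
\]

\begin{theorem}\label{thm.open}
Let $s\ge q>d$. There are $\delta,c>0$ such that, if $\|V-r^{-s}\|_q\le\delta$, then every configuration $\cC$ of density one satisfies
\[
e_V(\cC)\ge e_V(\Lambda)+c\liminf_{R\to\infty}D(\cC_R)/N_R .
\]
\end{theorem}

These theorems do not settle all of Conjecture \ref{conj}. They prove its first assertion for large $\rho$, and the whole statement when the exponent $6$ is replaced by one close to $2$. The thresholds $\rho_0$ and $q_0$ are not explicit. The planar case relies on a computer-assisted theorem from the preprint \cite{O2}, stated below as Theorem \ref{thm.aux}; the cases $d=8,24$ do not.

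The paper is arranged as follows. In Section 2 we show that sharpness of the Gaussian bounds by itself forces them to be strict in the ways we need, and we deduce a Riesz inequality with remainder. In Section 3 we prove that this remainder controls $D$ linearly, and we use it to absorb the short-range part of a perturbation; the long-range part is absorbed on the Fourier side. Section 4 gives numerical values that locate the case left open.

\section{Linear Programming Bounds}

Fix $s>d$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$ and $s$. We identify a radial function with its profile and write
\[
\widehat f(k)=\int f(x)e^{-2\pi ik\cdot x}dx,\qquad S_\omega(k):=\Big|\sum_{x\in\omega}e^{2\pi ik\cdot x}\Big|^2 .
\]
If $h$ is continuous and $h,\widehat h$ are integrable, then
\begin{equation}\label{eq.four}
E_h(\omega)=\int\widehat h\,S_\omega-h(0)N .
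\end{equation}
We use two linear functionals of a potential,
\[
\Sigma(V):=\sum_{0\ne\lambda\in\Lambda}V(|\lambda|),\qquad P(V):=-\frac1d\sum_{0\ne\lambda\in\Lambda}|\lambda|V'(|\lambda|).
\]
The first is $e_V(\Lambda)$, and the second is proportional to the pressure of $\Lambda$. The dual lattice $\Lambda^*$ is a rotation of $\Lambda$. Let $G_t(r):=e^{-\pi tr^2}$, so that $\widehat G_t=t^{-d/2}G_{1/t}$.

\begin{theorem}[{\cite[Theorem 1.2]{O2}; \cite[Theorem 1.9 and Section 6]{CKMRV}}]\label{thm.aux}
For every $t>0$ there is a real radial Schwartz function $f_t$ such that
\[
f_t\le G_t,\qquad \widehat f_t\ge0,\qquad f_t=G_t\ \text{on }\Lambda\setminus\{0\},\qquad \widehat f_t=0\ \text{on }\Lambda^*\setminus\{0\}.
\]
For $d=8,24$, moreover, $f_t(r)$ is continuous in $t$, and $f_t(r)<G_t(r)$ whenever $r>a$ and $r^2\notin2\Z$.
\end{theorem}

The passage from finite sets to infinite ones uses the following lemma, which is taken from \cite{CdCI,O2}.

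\begin{lemma}\label{lem.low}
If $M\ge0$ is continuous and $\cC$ has density one, then
\[
\liminf_{R\to\infty}\frac1{N_R}\int M\,S_{\cC_R}\ge M(0).
\]
\end{lemma}

\begin{proof}
Given $\delta>0$, choose a real Schwartz function $\varphi$ with $\widehat\varphi$ supported in some ball $B(0,L)$, with $\varphi\ge1$ on $B(0,1)$, and with $\|\varphi\|_2^2\le(1+\delta)\mathrm{vol}\,B(0,1)$. By Fourier inversion and the Cauchy--Schwarz inequality,
\[
N_R^2\le\Big(\sum_{x\in\cC_R}\varphi(x/R)\Big)^2\le R^d\|\varphi\|_2^2\int_{|k|\le L/R}S_{\cC_R}.
\]
Let $R\to\infty$ and then $\delta\to0$.
\end{proof}

Put
\[
F_t:=G_t-f_t\ge0,\qquad \kappa_t:=P(G_t)-\Sigma(G_t).
\]
Note that $\kappa_t\le Cte^{-\pi ta^2}$ for $t\ge1$. In the plane, Faulhuber and Petersen \cite{FP} derived positivity of $F_t$ and $\widehat f_t$ on $(0,a)$ from the numerical margins in \cite{O1}. The next two lemmas give what we need without looking inside the construction of $f_t$.

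\begin{lemma}\label{lem.expl}
We have $f_t(0)=\kappa_t\ge0$ and $\widehat f_t(0)=P(G_t)=t^{-d/2}(1-\kappa_{1/t})$. Furthermore,
\[
F_t\ge(G_t-\kappa_t)_+,\qquad \widehat f_t\ge H_t:=t^{-d/2}(G_{1/t}-\kappa_{1/t})_+ .
\]
\end{lemma}

\begin{proof}
The nonnegative functions $F_t$ and $\widehat f_t$ vanish together with their gradients on $\Lambda\setminus\{0\}$ and $\Lambda^*\setminus\{0\}$, respectively. Evaluate the Poisson formula
\[
\sum_{\lambda\in\Lambda}f_t(\ell\lambda)=\ell^{-d}\sum_{y\in\Lambda^*}\widehat f_t(y/\ell)
\]
and its derivative in $\ell$ at $\ell=1$. This gives $f_t(0)+\Sigma(G_t)=\widehat f_t(0)$ and $\widehat f_t(0)=P(G_t)$. Differentiating the Poisson formula for $G_t$ in the same way gives $P(G_t)=t^{-d/2}(1-\kappa_{1/t})$.

Since $\widehat f_t\ge0$, we have $|f_t|\le f_t(0)=\kappa_t$, which yields the first inequality. Since $F_t\ge0$, we have $\widehat F_t\le\widehat F_t(0)=t^{-d/2}\kappa_{1/t}$, which yields the second.
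\end{proof}

\begin{lemma}\label{lem.nondeg}
There are $t_0,r_1>0$ such that $F_t(r)\ge c(r-a)^2$ whenever $t_0\le t\le t_0+1$ and $|r-a|<r_1$.
\end{lemma}

\begin{proof}
Let $t\ge1$. The transform of $\Delta f_t$ vanishes on all of $\Lambda^*$, so $\sum_{\lambda\in\Lambda}\Delta f_t(\lambda)=0$. Also $\Delta F_t\ge0$ at the zeros of $F_t$. Hence
\[
4\pi^2\int|k|^2\widehat f_t=-\Delta f_t(0)=\sum_{\lambda\ne0}\Delta f_t(\lambda)\le\sum_{\lambda\ne0}\Delta G_t(\lambda)\le Ct^2e^{-\pi ta^2}.
\]
On the other hand, $\int\widehat f_t=\kappa_t\le Cte^{-\pi ta^2}$.

Write $f_t(r)=\int\widehat f_t(k)\,\Omega(2\pi|k|r)\,dk$, where
\[
\Omega(z)=\Gamma(d/2)(2/z)^{d/2-1}J_{d/2-1}(z).
\]
Because $d\ge2$, we have $|\Omega''(z)|\le Cz^{-1/2}$. For $r\ge a/2$, H\"older's inequality therefore gives
\[
|f_t''(r)|\le C\int|k|^{3/2}\widehat f_t\le Ct^{7/4}e^{-\pi ta^2}.
\]
For large $t$ and $|r-a|\le1/t$ we have $G_t''(r)\ge ct^2e^{-\pi ta^2}$. Thus there is $t_0$ such that $F_t''(r)\ge c$ for $t_0\le t\le t_0+1$ and $|r-a|<r_1:=1/(t_0+1)$. Since $F_t(a)=F_t'(a)=0$, the lemma follows.
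\end{proof}

We now pass to the Riesz potential through the representation
\[
r^{-s}=\int_0^\infty G_t(r)\,d\nu_s(t),\qquad d\nu_s:=\frac{\pi^{s/2}}{\Gamma(s/2)}\,t^{s/2-1}dt .
\]
Put $\theta:=\min\{1/2,(s-d)/4\}$.

\begin{proposition}\label{prop.riesz}
There are a lower semicontinuous $\Phi\ge0$ on $(0,\infty)$ and a continuous radial $H\ge0$ on $\R^d$ such that every $N$-point set satisfies
\begin{equation}\label{eq.riesz}
E_{r^{-s}}(\omega)\ge N\zeta(s)+E_\Phi(\omega)+\int H\,S_\omega-H(0)N .
\end{equation}
They have the following properties.

{\rm(i)} $\Phi>0$ on $(0,a)$, $\Phi(r)\ge cr^{-s}$ for $r\le a/2$, and $\Phi(r)\ge c(r-a)^2$ for $|r-a|<r_1$. If $d=8$ or $24$, then $\Phi(r)=0$ only when $r^2\in2\Z$.

{\rm(ii)} $H(0)=P(r^{-s})$, $H(k)>0$ for $|k|<a$, and $0\le H(0)-H(k)\le C|k|^{2\theta}$.
\end{proposition}

\begin{proof}
By \eqref{eq.four} and Lemma \ref{lem.expl},
\[
E_{G_t}(\omega)\ge N\Sigma(G_t)+E_{F_t}(\omega)+\int H_tS_\omega-H_t(0)N .
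\]
Put $H:=\int H_t\,d\nu_s(t)$. Replace $F_t$ by a nonnegative minorant and integrate in $t$. This proves \eqref{eq.riesz} with $\Phi$ equal to any one of
\[
\Phi_1:=\int(G_t-\kappa_t)_+\,d\nu_s,\qquad \Phi_2:=c(r-a)^2\,\mathbf 1_{|r-a|<r_1},\qquad \Phi_3:=\int_1^2F_t\,d\nu_s .
\]
For $\Phi_2$ we used Lemma \ref{lem.nondeg}. When $d=2$ we replace $\Phi_3$ by $0$. Let $\Phi$ be the average of the three functions.

If $r<a$, then $G_t(r)>\kappa_t$ for all large $t$. So $\Phi_1$ is positive and nonincreasing on $(0,a)$, and $\Phi_1\ge r^{-s}-C$. Together with Theorem \ref{thm.aux}, this proves (i).

In the same way, if $|k|<a$ then $H_t(k)>0$ for all small $t$. We have $0\le H_t\le H_t(0)=P(G_t)$, so $H$ is continuous and $H(0)=P(r^{-s})$. Finally,
\[
H_t(0)-H_t(k)\le\min\{P(G_t),\,\pi|k|^2t^{-d/2-1}\}\le P(G_t)^{1-\theta}\big(\pi|k|^2t^{-d/2-1}\big)^\theta .
\]
The right side is $\nu_s$-integrable, because $P(G_t)\le t^{-d/2}$, $\theta<(s-d)/2$, and $P(G_t)$ decays exponentially as $t\to\infty$. This proves (ii).
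\end{proof}

Choose a radial Schwartz function $K$ such that $\widehat K\ge0$ is positive exactly on $0<|k|<a$ and
\begin{equation}\label{eq.K}
\widehat K(k)^2\le\tfrac14\min\{1,|k|^\theta\}\,H(k).
\end{equation}
A sum of bump functions with rapidly decreasing coefficients will do for $\widehat K$. With $\mu_\omega:=\sum_{x\in\omega}\delta_x$, define the \emph{remainder}
\[
\cR(\omega):=E_\Phi(\omega)+\int\widehat K^2S_\omega=E_\Phi(\omega)+\int|K*\mu_\omega|^2 .
\]

\section{Proofs of Theorems \ref{thm.high}, \ref{thm.LJ} and \ref{thm.open}}

We use the following standard facts about the three lattices \cite{CS}.
\begin{itemize}
\item The minimal vectors $v$ generate $\Lambda$ and are permuted transitively by its automorphism group.
\item The matrices $vv^T$ span the symmetric matrices.
\item The minimal vectors at angle $\pi/3$ from a given one span $\R^d$.
\item All other nonzero vectors are longer than $1.2a$, and the covering radius is at most $a/\sqrt2$.
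\end{itemize}

Let $\Pi(\omega)$ be the number of ordered pairs of distinct points at distance less than $a/2$. By Proposition \ref{prop.riesz}, $\Pi\le C\cR$. Tile $\R^d$ by cubes $Q$ of diameter less than $a/2$, and put $n_Q:=\#(\omega\cap Q)$. Then $\sum n_Q(n_Q-1)\le\Pi$ and $n_Q^2\le1+2n_Q(n_Q-1)$. By the Cauchy--Schwarz inequality, for $Y\subset\omega$ and $R\ge1$,
\begin{equation}\label{eq.count}
\#\{(x,x')\in\omega^2:\ x,x'\in B(y,R)\text{ for some }y\in Y\}\le CR^{2d}(\#Y+\Pi).
\end{equation}

We need five lemmas. The first two are geometric. We say that two sets \emph{match within $\delta$} on a ball if each point of either set in that ball lies within $\delta$ of exactly one point of the other set.

\begin{lemma}\label{lem.chart}
There are $c_0,C_0>0$ with the following property. Let $x\in\omega$ and $R\ge1$, and suppose that
\[
\bar\eps:=\max\{\eps(y):y\in\omega\cap B(x,C_0R)\}\le c_0R^{-2}.
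\]
Then $\omega$ and $\Lambda_x$ match within $C_0R^2\bar\eps<a/100$ on $B(x,R)$. Moreover, for each $y\in\omega\cap B(x,R)$, some isometry carries $\Lambda_x$ onto $\Lambda_y$ and moves the points of $B(x,R)$ by at most $C_0R^2\bar\eps$.
\end{lemma}

\begin{proof}
Let $y,y'\in\omega\cap B(x,C_0R)$ with $|y-y'|\le3a$. Then $\Lambda_y$ and $\Lambda_{y'}$ match within $2\bar\eps$ on $B(y,5a)$. This pairs off their minimal vectors within $4\bar\eps$. Inner products of minimal vectors take finitely many values, so the pairing preserves them when $c_0$ is small. It therefore extends to an isometry of $\Lambda_y$ onto $\Lambda_{y'}$ that moves each $z\in\R^d$ by at most $C\bar\eps(1+|z-y|)$.

Given $z\in B(x,R)$, take points $z_0=x,z_1,\dots,z_l=z$ on the segment from $x$ to $z$, with spacing at most $a$ and $l\le CR$. Starting from $y_0=x$, choose $y_j\in\omega$ within $a$ of $z_j$. Each $y_{j+1}$ exists by the bound on the covering radius of $\Lambda_{y_j}$. If $z\in\omega$, take $y_l=z$. The composition of the resulting $l$ isometries carries $\Lambda_x$ onto $\Lambda_{y_l}$ and moves the points of $B(x,R+r_0)$ by at most $CR^2\bar\eps$. Since $\Lambda_{y_l}$ matches $\omega$ within $\bar\eps$ on $B(z,a)$, both claims follow.
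\end{proof}

A \emph{bond} of $\Lambda$ is a pair $b=\{\lambda,\lambda+v\}$ with $|v|=a$. For $u:\Lambda\to\R^d$, its linearized extension is
\[
\delta_b(u):=a^{-2}\,v\cdot\big(u(\lambda+v)-u(\lambda)\big).
\]
An \emph{infinitesimal motion} is an affine map with skew-symmetric linear part.

\begin{lemma}\label{lem.rigid}
There is $C_1\ge1$ such that, for every $R\ge1$ and every $u$, some infinitesimal motion $w$ satisfies
\[
|u-w|\le CR^2\max_{b\subset B(0,C_1R)}|\delta_b(u)|\qquad\text{on }\Lambda\cap B(0,R).
\]
\end{lemma}

\begin{proof}
Suppose first that $\delta_b(u)=0$ for all bonds of $\Lambda$. Minimal vectors $v,v'$ at angle $\pi/3$ generate a planar triangular lattice. Triangles are rigid, so on every coset of this lattice the component of $u$ in its plane is affine. Thus $v'\cdot\partial_v^2u=0$, where $\partial_v$ denotes the difference operator. Such $v'$ span $\R^d$, so $\partial_v^2u=0$ for every minimal $v$.

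Since the minimal vectors generate $\Lambda$, the function $u$ is a polynomial, and its second derivative in each direction $v$ vanishes. The matrices $vv^T$ span the symmetric matrices. Hence $u$ is affine, and for the same reason its linear part is skew-symmetric.

Next fix $L$, and restrict to $B(0,L)$ the solutions of $\delta_b(u)=0$, $b\subset B(0,L')$. These finite-dimensional spaces decrease with $L'$, so they are eventually constant. The limiting spaces for different $L$ restrict onto one another, so their elements extend to solutions on all of $\Lambda$. They are therefore infinitesimal motions.

Taking $L=5a$, linear algebra gives $L'$ such that any $u$ lies within $C\max_{b\subset B(0,L')}|\delta_b(u)|$ of an infinitesimal motion on $\Lambda\cap B(0,5a)$. The same holds around every lattice point. Comparing these motions along a chain of $O(R)$ overlapping balls, as in Lemma \ref{lem.chart}, completes the proof.
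\end{proof}

We next classify the sets whose remainder vanishes. It is essential that the conclusion excludes even a single defect. For stationary point processes in dimensions $8$ and $24$, related uniqueness theorems are proved in \cite{CCV}.

\begin{lemma}\label{lem.liouville}
Let $\omega\subset\R^d$ be nonempty, with $\Phi(|x-y|)=0$ for all $x\ne y$ in $\omega$, and with $K*\mu_\omega=0$. Then $\omega$ is an isometric copy of $\Lambda$.
\end{lemma}

\begin{proof}
Distances in $\omega$ are at least $a$, and none lies in $(a,a+r_1)$. On the open ball $|k|<a$, the distribution $\widehat\mu_\omega$ is supported at the origin. If $\chi$ is a Schwartz function with spectrum in this ball, then $\chi*\mu_\omega$ is a bounded polynomial, hence constant. So there is $\rho$ such that
\begin{equation}\label{eq.quad}
\chi*\mu_\omega\equiv\rho\,\widehat\chi(0)
\end{equation}
for all such $\chi$. Taking $\chi>0$ shows that $\rho>0$. It also follows that $\omega$ has density $\rho$, and that it meets every ball of a fixed large radius.

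We claim that $\rho\ge1$. Let $b<b'<a$, and choose $\chi$ as above with $\widehat\chi=1$ on $|k|\le b'$. As $t\to0$, the transform of $G_t-G_t*\chi$ and its derivatives have $L^1$ norm $O(e^{-\pi b^2/t})$. By \eqref{eq.quad},
\[
\sum_{y\in\omega}G_t(|x-y|)=\rho t^{-d/2}+O(e^{-\pi b^2/t})
\]
uniformly in $x$. By Poisson summation, the corresponding sum for $\rho^{-1/d}\Lambda$ is at least $\rho t^{-d/2}(1+e^{-\pi\rho^{2/d}a^2/t})$. Theorem \ref{thm.uo} forces $\rho^{1/d}a\ge b$, and the claim follows as $b\to a$.

Let $d=8$ or $24$, and assume $0\in\omega$. All squared distances are even, so $\omega$ generates an even lattice $L$, as in \cite[Section 8]{CE}. The covolume of $L$ is at least one, while its subset $\omega$ has density $\rho\ge1$. So $L$ is unimodular and $\rho=1$. For $\chi>0$ with sufficiently small spectrum, Poisson summation and \eqref{eq.quad} give $\chi*\mu_L=\chi*\mu_\omega$. Thus $\omega=L$. An even unimodular lattice with minimal distance at least $a$ is isometric to $\Lambda$ \cite{CS}.

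Let $d=2$. Every Voronoi cell of $\omega$ has area at least one, with equality only for the regular hexagon of inradius $a/2$ \cite{FT}. We call such a cell regular. The cells have bounded diameter, and the irregular ones have area at least $1+c'$ for some $c'>0$. Otherwise, by compactness, some irregular cell would have six neighbors at distances less than $a+r_1$. These distances would equal $a$, making the cell regular.

Let $h$ be the convolution of $(1+|x|^2)^{-2}$ with a positive Schwartz function of compact spectrum. Then $h>0$ and $|\partial^\alpha h|\le C_\alpha h$. Put $h_L:=h(\cdot/L)$. For large $L$, \eqref{eq.quad} gives
\[
\sum_{x\in\omega}h_L(x)=\rho\int h_L\ge\int h_L .
\]
Let $\gamma$ be one quarter of the integral of $|z|^2$ over a regular cell centered at $0$, and integrate $h_L-\gamma\Delta h_L$ over the cell of $x$. By Taylor's formula, the result is $(1+O(L^{-4}))h_L(x)$ for a regular cell, and at least $(1+c'/2)h_L(x)$ for an irregular one. Summing over all cells gives
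\[
\int h_L\ge(1-CL^{-4})\sum_{x\in\omega}h_L(x)+\frac{c'}2\sum_{x\text{ irregular}}h_L(x).
\]
Since $\int h_L=O(L^2)$, the last sum is $O(L^{-2})$. Letting $L\to\infty$ shows that every cell is regular, and so $\omega$ is a triangular lattice.
\end{proof}

A \emph{bond} of $\omega$ is an unordered pair $e=\{x,y\}$ whose extension $\tau_e:=|x-y|/a-1$ satisfies $|\tau_e|<1/10$. When Lemma \ref{lem.chart} applies, bonds of $\omega$ correspond to bonds of $\Lambda_x$. Identify $\Lambda_x$ with $\Lambda$, taking $x$ as the origin, and let $\lambda+u(\lambda)$ be the point of $\omega$ matched with $\lambda$. For corresponding bonds,
\begin{equation}\label{eq.tau}
\tau_e=\delta_b(u)+O(\max|u|^2).
\end{equation}

\begin{lemma}\label{lem.coercive}
Every finite set $\omega$ satisfies $D(\omega)\le C\,\cR(\omega)$.
\end{lemma}

\begin{proof}
We first show that, for each $\eta>0$,
\begin{equation}\label{eq.bad}
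\#\{x\in\omega:\eps(x)>\eta\}\le C_\eta\cR(\omega).
\end{equation}
Let $p(z):=(1+|z|)^{-d-1}$, and localize the remainder by setting
\[
\cR_x:=\sum_{y\ne y'}\Phi(|y-y'|)\,p(y-x)+\int|K*\mu_\omega(z)|^2\,p(z-x)\,dz .
\]
We claim that $\cR_x\ge c_\eta>0$ whenever $\eps(x)>\eta$. If not, there are sets $\omega_j\ni0$ with $\eps(0)>\eta$ and $\cR_0\to0$. Their occupation numbers $n_Q$ are bounded by a fixed polynomial, and on each bounded region they are eventually $a/2$-separated. So a subsequence converges locally to a set $\omega_\infty\ni0$, and $K*\mu_{\omega_j}\to K*\mu_{\omega_\infty}$ pointwise. By lower semicontinuity and Fatou's lemma, $\omega_\infty$ satisfies the hypotheses of Lemma \ref{lem.liouville}. Then $\eps(0)\to0$, a contradiction.

The sum of $\cR_x$ over the points having no neighbor closer than $a/2$ is at most $C\cR$. There are at most $\Pi\le C\cR$ other points. This proves \eqref{eq.bad}.

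Now let $R_1:=C_1(r_0+1)$, and let $\bar\eps(x)$ be the maximum of $\eps$ on $\omega\cap B(x,C_0R_1)$. Let $X$ be the set of points with $\bar\eps(x)\le\eta$, where $\eta$ is small. For $x\in X$, Lemma \ref{lem.chart} gives a displacement $u=O(\bar\eps(x))$. By \eqref{eq.tau} and Lemma \ref{lem.rigid}, $u$ is within $C\max|\tau_e|+C\bar\eps(x)^2$ of an infinitesimal motion on $B(0,r_0+1)$, the maximum being over bonds within $R_1+1$ of $x$. That motion has size $O(\bar\eps(x))$, so it generates an isometry with a further error $O(\bar\eps(x)^2)$. Hence
\[
\eps(x)\le C\max|\tau_e|+C\bar\eps(x)^2 .
\]
For small $\eta$, these bonds satisfy $\tau_e^2\le C\Phi(a+a\tau_e)$. The set $X$ is $a/2$-separated, so squaring and summing gives
\[
\sum_{x\in X}\eps(x)^2\le CE_\Phi(\omega)+C\eta^2D(\omega),
\]
with $C$ independent of $\eta$. By \eqref{eq.count} and \eqref{eq.bad}, at most $C_\eta\cR$ points lie outside $X$. Fixing $\eta$ with $C\eta^2\le1/2$ proves the lemma.
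\end{proof}

The last lemma bounds the effect of a short-range potential of zero pressure. A termwise estimate would only give $\sqrt{N\cR}$. The linear bound comes from a cancellation of first-order terms, in the spirit of Theil's resummation \cite{Th}.

\begin{lemma}\label{lem.short}
There is an integer $n=n(d)>d+1$ with the following property. Put
\[
|U|_*:=\sup_{r\le a/2}r^s|U(r)|+\sup_{r\ge a/4}r^n\big(|U(r)|+|U'(r)|+|U''(r)|\big).
\]
If $|U|_*<\infty$ and $P(U)=0$, then every $N$-point set satisfies
\[
|E_U(\omega)-N\Sigma(U)|\le C\,|U|_*\,\cR(\omega).
\]
\end{lemma}

\begin{proof}
Let $n_0$ be half the number of minimal vectors, and put $T(\omega):=-(d/n_0)\sum_e\tau_e$, summing over all bonds of $\omega$. We shall prove that, if $R\ge1$ and $g$ is supported in $[0,R]$ with $C^2$ norm at most one, then
\begin{equation}\label{eq.piece}
|E_g(\omega)-N\Sigma(g)-P(g)T(\omega)|\le CR^{n-2}(D+\Pi)
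\end{equation}
for some $n=n(d)$.

This suffices. By a partition of unity, $U$ is the sum of a term supported in $(0,a/2]$ and bounded by $C|U|_*\Phi$, and of terms $g_j$, $j\ge1$, supported in $[0,j+1]$ with $C^2$ norm at most $C|U|_*j^{-n}$. Sum \eqref{eq.piece} over $j$, and use $\sum_jP(g_j)=0$ and Lemma \ref{lem.coercive}.

To prove \eqref{eq.piece}, consider the linear functional
\[
\ell(u):=\sum_{\lambda\ne0}g'(|\lambda|)\frac{\lambda}{|\lambda|}\cdot\big(u(\lambda)-u(0)\big).
\]
It vanishes on infinitesimal motions. By Lemma \ref{lem.rigid}, $|\ell(u)|\le CR^{d+2}\max|\delta_b(u)|$, with $b$ ranging over the bonds in $B(0,C_1R)$. The Hahn--Banach theorem gives coefficients $c_b$ on these bonds such that
\[
\ell=\sum_bc_b\delta_b,\qquad \sum_b|c_b|\le CR^{d+2}.
\]
By averaging, we may take the $c_b$ invariant under the automorphisms of $\Lambda$. Testing with $u(\lambda)=\lambda$ gives $\sum_bc_b=-dP(g)$. The automorphisms permute the $n_0$ bond directions transitively, so for every bond $b$,
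\begin{equation}\label{eq.sumrule}
\sum_{\lambda\in\Lambda}c_{b-\lambda}=-dP(g)/n_0 .
\end{equation}

Call $x\in\omega$ \emph{good} if Lemma \ref{lem.chart} applies at $x$ with radius $2C_1R+4a$, and let $\bar\eps(x)$ be the maximum appearing there. For good $x$ the displacement satisfies $|u|\le CR^2\bar\eps(x)$. Taylor's formula and \eqref{eq.tau} give
\[
\sum_{y\ne x}g(|x-y|)=\Sigma(g)+\sum_ec(x,e)\tau_e+O\big(R^{d+6}\bar\eps(x)^2\big).
\]
Here $c(x,e)$ is the coefficient of the bond of $\Lambda_x$ matched with $e$, and is zero if there is none. By invariance, it does not depend on how $\Lambda_x$ is identified with $\Lambda$. Good points are $a/2$-separated, so the error terms add up to at most $CR^{2d+6}D$.

Suppose that all points within $C_1R+a$ of a bond $e$ are good. Use the lattice attached to one endpoint of $e$, and let $b$ be the bond matched with $e$. If $x$ is matched with $\lambda$, the last assertion of Lemma \ref{lem.chart} shows that $c(x,e)=c_{b-\lambda}$. So \eqref{eq.sumrule} gives $\sum_xc(x,e)=-dP(g)/n_0$. This is exactly the coefficient of $\tau_e$ in $P(g)T(\omega)$.

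It remains to bound the contributions of the points that are not good, and of the bonds within $C_1R+a$ of them. Each such contribution is at most a fixed power of $R$. Each is attached to a point or pair lying within $CR$ of the set $Y:=\{y:\eps(y)>cR^{-2}\}$. Since $\#Y\le CR^4D$, the estimate \eqref{eq.piece} follows from \eqref{eq.count}.
\end{proof}

We set $J:=n+2$. Call a radial function $h$ \emph{band-limited} if $\widehat h$ is supported in $|k|\le a/2$ and $|h|+|x||\nabla h|=O(|x|^{-q})$ for some $q>d$. For such $h$, Poisson summation gives $\sum_{\lambda}h(\ell\lambda)=\ell^{-d}\widehat h(0)$ for $\ell$ near $1$. Hence
\begin{equation}\label{eq.band}
\Sigma(h)=\widehat h(0)-h(0),\qquad P(h)=\widehat h(0).
\end{equation}

\begin{proposition}\label{prop.main}
There is $\delta_0=\delta_0(s,d)>0$ with the following property. Suppose that $V=r^{-s}+U+h$, where $h$ is band-limited and
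\[
P(U)=0,\qquad |U|_*\le\delta_0,\qquad M:=H+\widehat h-\widehat K^2\ge0 .
\]
Then $M$ is continuous, $M(0)=P(V)$, and every $N$-point set satisfies
\begin{equation}\label{eq.main}
E_V(\omega)\ge N\Sigma(V)+c\,D(\omega)+\int M\,S_\omega-M(0)N .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq.four} and \eqref{eq.band}, $E_h(\omega)=N\Sigma(h)+\int\widehat hS_\omega-\widehat h(0)N$. Add this to \eqref{eq.riesz} and to the bound of Lemma \ref{lem.short}. Since $\widehat K(0)=0$, we obtain
\[
E_V(\omega)\ge N\Sigma(V)+(1-C\delta_0)\cR(\omega)+\int M\,S_\omega-M(0)N .
\]
Take $\delta_0=1/(2C)$ and apply Lemma \ref{lem.coercive}. Finally, $M(0)=P(r^{-s})+P(h)=P(V)$.
\end{proof}

We now describe how to split a perturbation as $U+h$. By Proposition \ref{prop.riesz}(ii), there is $k_0\in(0,a/2]$ such that
\begin{equation}\label{eq.k0}
H(k)\ge H(0)\big(1-\tfrac14|k|^\theta\big)\qquad(|k|\le k_0).
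\end{equation}
Note that $k_0\le1$. Fix a radial Schwartz function $\chi$ such that $0\le\widehat\chi\le1$, $\widehat\chi=1$ near $0$, and $\widehat\chi$ is supported in $|k|\le k_0$.

Suppose that $g$ is radial and that $\widetilde g\in C^J(\R^d)$ is a radial function satisfying
\begin{equation}\label{eq.symbol}
|g-\widetilde g|_*\le A,\qquad |\partial^\alpha\widetilde g(x)|\le A(1+|x|)^{-q-|\alpha|}\quad(|\alpha|\le J),
\end{equation}
where $q>d$. The function $\chi$ has integral one and vanishing higher moments. Taylor's formula of order $n$ therefore shows that $\widetilde g-\chi*\widetilde g$ and its first two derivatives are $O(A(1+|x|)^{-n})$. Put
\begin{equation}\label{eq.split}
b:=P(g-\chi*\widetilde g),\qquad h:=\chi*\widetilde g+b\chi,\qquad U:=g-h .
\end{equation}
Then $h$ is band-limited, and $P(U)=0$ because $P(\chi)=1$. Moreover,
\begin{equation}\label{eq.small}
|U|_*+|b|\le CA,\qquad\text{with $C$ independent of }q .
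\end{equation}

We can now prove the theorems.

\begin{proof}[\textbf{Proof of Theorem \ref{thm.open}}]
Let $g:=V-r^{-s}$. Let $\widetilde g$ be $g$ times a smooth cutoff that vanishes for $r\le a/4$ and equals one for $r\ge a/2$. Then \eqref{eq.symbol} holds with $A=C\delta$. The function $h$ in \eqref{eq.split} satisfies
\[
|\widehat h|\le(\|\widetilde g\|_1+|b|)\,\widehat\chi\le C_q\delta\,\widehat\chi .
\]
For small $\delta$ we thus have $|U|_*\le\delta_0$ and $|\widehat h|\le H(0)/4$. By \eqref{eq.K} and \eqref{eq.k0}, $M\ge0$ on $|k|\le k_0$. Outside that ball $\widehat h=0$, and $M\ge0$ by \eqref{eq.K}. Apply \eqref{eq.main} to $\cC_R$, divide by $N_R$, and use Lemma \ref{lem.low}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.high}}]
Decreasing $q$ if necessary, assume $d<q<s$. Put $\ell:=\rho^{-1/d}$ and $W:=V-r^{-s}$. The problem for $V$ at density $\rho$ is equivalent to the problem at density one for
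\[
\ell^sV(\ell r)=r^{-s}+g_\ell(r),\qquad g_\ell(r):=\ell^sW(\ell r).
\]
Given $\eta>0$, choose $r_\eta>0$ such that $r^j|W^{(j)}(r)|\le\eta r^{-s}$ for $r\le r_\eta$ and $j\le J$. For $r\ge r_\eta$, we have $r^j|W^{(j)}(r)|\le C_\eta r^{-q}$. Consequently
\[
\|g_\ell\|_q\le\max\{\eta,\,C_\eta\ell^{s-q}\}.
\]
So $\|g_\ell\|_q\to0$ as $\rho\to\infty$, and Theorem \ref{thm.open} applies for large $\rho$.

If a periodic $\cC$ of density one is a ground state of the rescaled problem, then $\liminf D(\cC_R)/N_R=0$. By periodicity, $\eps(x)=0$ for every $x\in\cC$. Lemma \ref{lem.chart}, with $R$ arbitrarily large, shows that $\cC$ is a copy of $\Lambda$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.LJ}}]
Rescaling from density $\rho$ to density one turns $V$ into a positive multiple of
\[
V_\beta:=r^{-s}-\beta r^{-q},\qquad \beta=\rho^{-(s-q)/d}.
\]
The density $\rho_*$ corresponds to $\beta_*:=s\zeta(s)/(q\zeta(q))$, for which $P(V_{\beta_*})=0$. Since $\zeta(q)\to\infty$ as $q\to d^+$, we have $\beta_*\to0$. The perturbation is not small in $L^1$ at infinity, however, so we must check the condition $M\ge0$ directly.

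Assume $q\le d+\theta$, and put
\[
g:=-\beta_*r^{-q},\qquad \gamma:=\int_0^1G_t\,d\nu_q(t),\qquad \widetilde g:=-\beta_*\gamma .
\]
Then \eqref{eq.symbol} holds with $A=C\beta_*$, uniformly in $q$. Define $b,h,U$ by \eqref{eq.split}. By \eqref{eq.small}, if $q$ is close enough to $d$, then $|U|_*\le\delta_0$ and $|b|\le H(0)/3$.

We have $\widehat h=\widehat\chi\,(b-\beta_*\widehat\gamma)$ and $H(0)+\widehat h(0)=P(V_{\beta_*})=0$. Thus
\[
\beta_*\widehat\gamma(0)=H(0)+b\ge\tfrac23H(0).
\]
Up to a positive factor, $\widehat\gamma(k)$ equals $\int_0^1t^{(q-d)/2-1}e^{-\pi|k|^2/t}dt$. For $|k|\le1$, the range $t\le|k|^2$ gives
\[
\widehat\gamma(0)-\widehat\gamma(k)\ge(1-e^{-\pi})|k|^{q-d}\,\widehat\gamma(0)\ge\tfrac34|k|^\theta\,\widehat\gamma(0).
\]
It follows that $b-\beta_*\widehat\gamma(k)\ge-H(0)(1-\frac12|k|^\theta)$. The right side is negative and $0\le\widehat\chi\le1$, so the same lower bound holds for $\widehat h(k)$. By \eqref{eq.k0} and \eqref{eq.K},
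\[
H(k)+\widehat h(k)\ge\tfrac14H(0)|k|^\theta\ge\widehat K(k)^2\qquad(|k|\le k_0).
\]
For $|k|>k_0$ we again have $M\ge0$ by \eqref{eq.K}.

Therefore \eqref{eq.main} holds for $V_{\beta_*}$, with $M\ge0$ and $M(0)=0$. After rescaling, this is the first inequality in (ii).

For the second, take the $N$ points of $\rho_*^{-1/d}\Lambda$ nearest to the origin. They fill a ball of radius $R\le CN^{1/d}$. The contribution of a point at distance $t$ from its boundary differs from $e_*$ by $O((1+t)^{d-q})$. Since $q<d+1$, the total difference is $O(R^{2d-q})=O(N^{2-q/d})$.

The inequality \eqref{eq.main} also holds for $V_0=r^{-s}$, with $U=h=0$. Taking convex combinations, we obtain an inequality of the same form for $V_\beta$ whenever $0\le\beta\le\beta_*$. Lemma \ref{lem.low} and the last paragraph of the preceding proof now give (i) for $\rho\ge\rho_*$.

Finally, (ii) shows that every configuration has lower energy at least $e_*$. If $\rho<\rho_*$, intersect $\rho_*^{-1/d}\Lambda$ with a circular cone at the origin that occupies the fraction $\rho/\rho_*$ of all directions. This configuration has density $\rho$ and energy $e_*$.
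\end{proof}

\section{Numerics}

The proof of Theorem \ref{thm.LJ} succeeds because the zero-pressure coupling $\beta_*$ is small. The table gives rounded values of $\beta_*$ in the plane for $s=12$. Here $a^q\zeta(q)$ is the usual lattice sum at nearest-neighbor distance one, and $a^{12}\zeta(12)\approx6.010$. None of these numbers is used in the proofs.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$q$ & $a^q\zeta(q)$ & $\beta_*$\\
\hline
$6$ & $6.376$ & $1.22$\\
$4$ & $7.711$ & $1.32$\\
$3$ & $11.034$ & $1.14$\\
$q\to2^+$ & $\sim 7.255/(q-2)$ & $\sim 2.42\,(q-2)$\\
\hline
\end{tabular}
\end{center}

For the $12$--$6$ potential, Theorem \ref{thm.high} covers an interval of couplings $0\le\beta\le\beta_0$. Conjecture \ref{conj} asks for $\beta_0=\beta_*\approx1.22$, corresponding to the density $\rho_*\approx0.93$. The constant in Lemma \ref{lem.coercive} comes from a compactness argument and gives no numerical value for $\beta_0$. Reaching $\beta_*$ by this method would require effective and nearly optimal forms of Lemmas \ref{lem.coercive} and \ref{lem.short}, and we leave this open.

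\begin{thebibliography}{99}

\bibitem{Be} L. B\'etermin, Optimality of the triangular lattice for Lennard-Jones type lattice energies: a computer-assisted method, \emph{J. Phys. A} 56 (2023), 145204.

\bibitem{BZ} L. B\'etermin and P. Zhang, Minimization of energy per particle among Bravais lattices in $\R^2$: Lennard-Jones and Thomas-Fermi cases, \emph{Commun. Contemp. Math.} 17 (2015), 1450049.

\bibitem{BL} X. Blanc and M. Lewin, The crystallization conjecture: a review, \emph{EMS Surv. Math. Sci.} 2 (2015), 255--306.

\bibitem{BHS} S. V. Borodachov, D. P. Hardin and E. B. Saff, Asymptotics for discrete weighted minimal Riesz energy problems on rectifiable sets, \emph{Trans. Amer. Math. Soc.} 360 (2008), 1559--1580.

\bibitem{CCV} A. Cohen, H. Cohn and M. Viazovska, The stealthiest particle configurations in 8 and 24 dimensions, arXiv:2609.03121.

\bibitem{CdCI} H. Cohn and M. de Courcy-Ireland, The Gaussian core model in high dimensions, \emph{Duke Math. J.} 167 (2018), 2417--2455.

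\bibitem{CE} H. Cohn and N. Elkies, New upper bounds on sphere packings I, \emph{Ann. of Math.} 157 (2003), 689--714.

\bibitem{CK} H. Cohn and A. Kumar, Universally optimal distribution of points on spheres, \emph{J. Amer. Math. Soc.} 20 (2007), 99--148.

\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, Universal optimality of the $E_8$ and Leech lattices and interpolation formulas, \emph{Ann. of Math.} 196 (2022), 983--1082.

\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem{FP} M. Faulhuber and P. Petersen, Uniqueness of the hexagonal lattice's universal optimality, arXiv:2611.06278.

\bibitem{FT} L. Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.

\bibitem{GR} C. S. Gardner and C. Radin, The infinite-volume ground state of the Lennard-Jones potential, \emph{J. Stat. Phys.} 20 (1979), 719--724.

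\bibitem{HLSS} D. P. Hardin, T. Lebl\'e, E. B. Saff and S. Serfaty, Large deviation principles for hypersingular Riesz gases, \emph{Constr. Approx.} 48 (2018), 61--100.

\bibitem{HMS} D. P. Hardin, T. J. Michaels and E. B. Saff, Asymptotic linear programming lower bounds for the energy of minimizing Riesz and Gauss configurations, \emph{Mathematika} 65 (2019), 157--180.

\bibitem{HS} D. P. Hardin and E. B. Saff, Minimal Riesz energy point configurations for rectifiable $d$-dimensional manifolds, \emph{Adv. Math.} 193 (2005), 174--204.

\bibitem{HR} R. C. Heitmann and C. Radin, The ground state for sticky disks, \emph{J. Stat. Phys.} 22 (1980), 281--287.

\bibitem{Le} T. Lebl\'e, The hexagonal lattice is universally locally optimal, arXiv:2511.03353.

\bibitem{MS} C. B. Muratov and T. M. Simon, Wigner crystallization in the plane, arXiv:2612.00414.

\bibitem{O1} OpenAI, Universal optimality of the triangular lattice, preprint, September 23, 2026, \texttt{github.com/openai/math}.

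\bibitem{O2} OpenAI, An atomic certificate for triangular-lattice universal optimality, preprint, September 26, 2026, \texttt{github.com/openai/math}.

\bibitem{Th} F. Theil, A proof of crystallization in two dimensions, \emph{Comm. Math. Phys.} 262 (2006), 209--236.

\end{thebibliography}

\end{document}
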